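\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\lra}{\leftrightarrow}

\title{The near-critical scaling limit of the planar\\ random-cluster model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the correlation length of the FK-Ising model, defined by crossing probabilities, is asymptotic to a constant times $|p-p_c|^{-1}$. More generally, for every cluster weight $q\in(1,4]$, the near-critical random-cluster model on $\Z^2$ has a scaling limit, and Kesten's scaling relation holds with an exact constant. The proof shows that raising $p$ has the same macroscopic effect as opening a sparse Poisson family of boxes in the critical model.
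\end{abstract}

\section{Introduction}

\paragraph{The random-cluster model near its critical point.}
Fix $q\in(1,4]$. On a finite subgraph $G$ of $\Z^2$ with boundary condition $\xi$, the random-cluster measure $\phi^\xi_{G,p}$ gives a set $\omega$ of open edges a weight $(\frac p{1-p})^{|\omega|}q^{k(\omega,\xi)}$, where $k$ counts clusters. Free and wired boundary conditions are denoted by $0$ and $1$. The critical point is $p_c=\sqrt q/(1+\sqrt q)$ \cite{BD}, and the infinite-volume measure is unique \cite{DST}. We often use the parameter
\[
h=\log\frac{p}{(1-p)\sqrt q}\sim\frac{p-p_c}{p_c(1-p_c)},
\]
whose sign is reversed by duality. We write $\phi_h$ for the infinite-volume measure and $\phi_c$ for the critical one.

\paragraph{Correlation length and mixing rate.}
Fix $\rho>0$ and let $\mathsf R_n=[0,n]\times[0,\rho n]$, with $n\ge\max(1,1/\rho)$. Let $\pi^\xi_n(p)$ be the probability of an open vertical crossing of $\mathsf R_n$. Here $\xi=0$ and $\xi=1$ refer to the free and wired measures on $\mathsf R_n$, and $\xi=\infty$ to the infinite-volume measure.

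\begin{definition}[Correlation length]
For $p<p_c$, $L^\xi_{\rho,\ep}(p)$ is the least integer $n$ with $\pi_n^\xi(p)\le\ep$. For $p>p_c$, it is the least integer $n$ with $\pi_n^\xi(p)\ge1-\ep$.
\end{definition}

We always take $0<\ep<\ep_0:=\inf_n\min\{\pi^\xi_n(p_c),1-\pi^\xi_n(p_c)\}$. In the cases treated below, $\ep_0>0$ by RSW estimates. For $\ep>\ep_0$ the length stays bounded on one side of $p_c$.

For $q=2$, Duminil-Copin, Garban and Pete \cite{DGP} proved that
\[
\frac{c}{|p-p_c|}\le L^\xi_{\rho,\ep}(p)\le\frac{C}{|p-p_c|}\log\frac1{|p-p_c|}.
\]
The logarithm was removed by Duminil-Copin and Manolescu \cite{DM}; see also Park \cite{Park}. Let $\La_n=[-n,n]^2$ and let $e$ be an edge at the origin. The paper \cite{DM} introduced the \textbf{mixing rate}
\[
\Delta(n)=\phi^1_{\La_n,p_c}(\omega_e)-\phi^0_{\La_n,p_c}(\omega_e),
\]
and extended Kesten's relation \cite{Kesten} to $1<q\le4$ in the form $|p-p_c|L^2\Delta(L)\asymp1$. The exponent of $\Delta$ has since been identified \cite{LWZ,Pei,Chen}. These results determine $L$ at best up to multiplicative constants.

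\paragraph{Statements of the results.}
We first obtain the exact asymptotics for FK-Ising.

\begin{theorem}\label{t.ising}
Let $q=2$, $\rho>0$, $\xi\in\{0,1,\infty\}$ and $\ep<\ep_0$. There are constants $C_\pm=C_\pm(\rho,\ep,\xi)\in(0,\infty)$ such that
\[
L^\xi_{\rho,\ep}(p)\sim\frac{C_\pm}{|p-p_c|}\qquad\text{as }p\to p_c^\pm.
\]
\end{theorem}

For the other cluster weights, Kesten's relation becomes an asymptotic identity.

\begin{theorem}\label{t.kesten}
Let $1<q\le4$. The function $\Delta$ is regularly varying, with some index $-\iota\in(-2,0)$. For $\rho>0$, $\ep<\ep_0$ and $L=L^\infty_{\rho,\ep}(p)$, the quantity
\[
|p-p_c|\,L^2\Delta(L)
\]
has a limit in $(0,\infty)$ as $p\to p_c$ from either side.
\end{theorem}

In particular, $L$ is a regularly varying function of $|p-p_c|$ with index $-1/(2-\iota)$, and the ratio of the lengths given by two choices of $(\rho,\ep)$ converges. Both theorems come from the convergence of the whole model. Set
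\[
\tau(n)=\frac1{n^2\Delta(n)}.
\]

\begin{theorem}[Near-critical scaling limit]\label{t.limit}
Let $1<q\le4$ and $\lambda\in\mathbb R$. Let $\omega$ have law $\phi_{h_n}$, where $h_n/\tau(n)\to\lambda$. Then $\frac1n\omega$ converges in law, in the quad-crossing space of Schramm and Smirnov \cite{SS}, to a measure $\mu_\lambda$ depending only on $q$ and $\lambda$. Dilation by $b$ maps $\mu_\lambda$ to $\mu_{b^{\iota-2}\lambda}$.

The crossing probability of each axis-parallel rectangle converges. Its limit is a continuous, strictly increasing function of $\lambda$ with range $(0,1)$.
\end{theorem}

We take as an input the convergence of the interfaces \emph{at} $p_c$. For $q=2$ this is due to Kemppainen and Smirnov \cite{KS}. For the other values of $q$ it comes from the 2026 preprints \cite{OAIcrit,ADHLM}, and our theorems for $q\ne2$ depend on them. This input is first used in Subsection~\ref{s.crit}. Conformal invariance of the limit is not needed.

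For Bernoulli percolation on the triangular lattice, the analogue of Theorem~\ref{t.limit} is due to Garban, Pete and Schramm \cite{GPS18}. Their construction opens pivotal points in a Poissonian way, and it was shown in \cite{DGP,DM} that pivotals do not govern the near-critical regime when $q>1$. For $q=2$, Park \cite{Park} proved convergence of the near-critical crossing probability under alternating free and wired boundary conditions, and \cite{OAImass} proves convergence of the near-critical Dobrushin interface. Both are specific to the Ising model. Garban and Kupiainen \cite{GK} showed that subsequential near-critical limits of FK-Ising are singular with respect to the critical limit. We know of no earlier convergence result in the near-critical regime for $q\neq1,2$.

\paragraph{Temperature as a gas of holes.}
A \emph{hole} is a box in which all edges are forced to be open. We show that the measure at $h>0$ is macroscopically close to the critical measure with a Poisson family of holes of size $s$, for any $s$ much smaller than the correlation length. When $s$ is a small multiple of that length, the second model is determined by the critical scaling limit.

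The comparison rests on a \textbf{ratio limit theorem}: seen from far away, the effect of an increasing local perturbation is described by one number, its \emph{charge}. We derive it from a Harnack-type inequality for covariances. Small holes can then be traded for larger ones of the same total charge.

Several ideas are borrowed. Ratio limit theorems play a similar role for percolation in \cite{GPS13}. Transmitting influence through one extra wiring is the ``boosting'' idea of \cite{DM}. The contraction argument is of Doeblin type, and the comparison of partial derivatives follows Aizenman and Grimmett \cite{AG}. The emergence of a mass from many small holes is familiar in homogenization \cite{CM}.

\section{Proofs of Theorems \ref{t.ising}, \ref{t.kesten} and \ref{t.limit}}

\subsection{Basic properties and known estimates}

An \emph{FK measure} is a random-cluster measure on a finite subgraph of $\Z^2$, with arbitrary weights $p_e\in[0,1]$, in which arbitrary sets of vertices may be wired. Connections $a\lra b$ may use the wirings; crossings may not. Our estimates are uniform in the graph, so they pass to infinite volume. A measure is \emph{$p$-homogeneous} on a region if all weights there equal $p$ and no interior vertex is wired. It is \emph{critical} there if moreover $p=p_c$. We write $\phi^{B\to i}$ for $\phi$ with the weights in $B$ set to $i\in\{0,1\}$.

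We use freely the FKG inequality, the domain Markov property, and monotonicity in weights and wirings \cite{Grimmett}. Differentiation gives $\partial_{h_e}\phi(g)=\Cov(\omega_e,g)$. For increasing $f,g$ and a set $S$ of edges, $\phi(f\mid\omega_S)$ is increasing, and
\begin{equation}\label{e.cond}
\Cov(f,g)\ge\Cov\big(\phi(f\mid\omega_S),g\big).
\end{equation}
If $\phi^+$ is obtained by wiring $a$ to $b$, and $x=\mathbf 1_{a\lra b}$, then
\begin{equation}\label{e.wire}
\phi^+(g)-\phi(g)=\frac{(q-1)\,\Cov(g,x)}{1+(q-1)\phi(x)}.
\end{equation}

\paragraph{Results used.}
Let $L_*(p)$ be the characteristic length of \cite{DM}, with $L_*(p_c)=\infty$. There is $\delta>0$ such that the following hold.
\begin{enumerate}
\item[(P1)] \emph{RSW} (\cite{DST}, \cite[Theorem 2.1]{DM}). If $n\le KL_*(p)$, the dilate by $n$ of a fixed rectangle is crossed with probability bounded away from $0$ and $1$, under any boundary condition at distance $\eta n$. For $q=2$, the boundary condition may be placed on the rectangle itself \cite[Theorem 1.3]{DGP}. At $p_c$, the laws on $\La_r$ under any two boundary conditions on $\La_{2r}$ have bounded densities with respect to each other.
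\item[(P2)] For $r\le R$, we have $(r/R)^{2-\delta}\lesssim\Delta(R)/\Delta(r)\lesssim(r/R)^\delta$. For $R\ge2r$, the wired and free critical measures on $\La_R$ give the crossing event $\cC(\La_r)$ probabilities whose difference is $\asymp\Delta(R)/\Delta(r)$.
\item[(P3)] If $f$ depends on the edges of $\La_r$ and $R\ge2r$, then for every $\xi$,
\[
|\phi^\xi_{\La_R,p_c}(f)-\phi_c(f)|\lesssim\frac{\Delta(R)}{\Delta(r)}\,\phi_c(|f|).
\]
\item[(P4)] Let $A_4(r,R)$ be the event that two distinct clusters of $\La_R\setminus\La_r$ join its two boundaries. If $\phi$ is critical on $\La_R$, then $\phi(A_4(r,R))\lesssim(r/R)^\delta\Delta(R)/\Delta(r)$.
\item[(P5)] We have $\tau(L_*(p))\asymp|h|$. The mixing rate at parameter $p$ is $\asymp\Delta(R)$ for $R\le L_*(p)$. Under $\phi_h$, crossing probabilities of rectangles at scale $n$ tend to $0$ (if $h<0$) or $1$ (if $h>0$) as $n/L_*(p)\to\infty$.
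\end{enumerate}
Items (P2)--(P4) are \cite[Theorem 1.6 and Proposition 1.8]{DM}, combined with (P1) and the quasi-multiplicativity of the four-arm probability. In (P3), the general case follows from the free and wired cases, since densities between ordered boundary conditions are increasing. Item (P5) is \cite[Theorems 1.3 and 1.6(iii), and Section 1.4]{DM}.

\paragraph{Two standard consequences.}

\begin{lemma}\label{l.cont}
Let $Q,Q'$ be rectangles at scale $n\le KL_*(p)$ whose sides are within distance $\eta n\geq1$ of each other. If $\phi$ is $p$-homogeneous on a macroscopic neighbourhood of them, then $\phi(\cC(Q)\triangle\cC(Q'))\le C\eta^c$. For $q=2$, it suffices that $\phi$ be $p$-homogeneous on a rectangle containing both.
\end{lemma}

\begin{proof}
We move one side at a time. By duality, it suffices to treat vertical crossings when $Q'$ is obtained by raising the top of $Q$. Explore the leftmost open crossing $\Gamma$ of $Q$. With probability $1-C\eta^c$, a dual path keeps its top endpoint at distance $\sqrt\eta\,n$ from the top right corner. Consider the dyadic annuli around this endpoint with radii between $2\eta n$ and $\sqrt\eta\,n$. The region to the right of $\Gamma$ is unexplored and $\Gamma$ is wired. By (P1), each annulus therefore contains a path in $Q'$ from $\Gamma$ to the top of $Q'$, with conditional probability at least $c$.
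\end{proof}

A function $g$ is \emph{exterior} to a box $B$ if it is increasing and depends on the edges of $B$ only through the partition of $\partial B$ that they induce. The crossing event of a quad is exterior to any box that avoids the boundary of the quad.

For nested rectangles $B\subset B'$, cover $B'\setminus B$ by four rectangles along the sides of $B'$, disjoint from $B$. Let $\cO=\cO(B,B')$ be the event that all four are crossed in the long direction. Let $\cO^*$ be the event that none is crossed in the short direction. These events force an open, respectively dual, circuit around $B$. Let $\phi$ be homogeneous on $B'$. Conditioning on the outermost or innermost circuit and using FKG gives
\begin{align}
\phi^1_{B'}(f)&\le\phi(f\mid\cO)\le\phi^1_B(f)&&\text{for increasing $f$ of the edges of $B$},\label{e.in}\\
\phi^{B\to1}(g)&\le\phi(g\mid\cO)\le\phi^{B'\to1}(g)&&\text{for $g$ exterior to $B'$}.\label{e.out}
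\end{align}
For $\cO^*$, replace $1$ by $0$ and reverse the inequalities. The first inequality of \eqref{e.in} also holds for increasing functions of the boundary condition induced on $B$. In \eqref{e.out}, the weights and wirings in the interior of $B$ may be arbitrary.

\subsection{A Harnack inequality for covariances}

Let $\cV_r$ be the space of functions of the boundary condition on $\La_r$, modulo constants, with norm $\|F\|=\max F-\min F$. We view $F\in\cV_r$ as a random variable by evaluating it at the boundary condition induced by the outside of $\La_r$. For $R\ge r$, define $T_RF\in\cV_R$ by $T_RF(\xi)=\phi^\xi_{\La_R,p}(F)$. Define $T_Rf$ in the same way for a function $f$ of the edges of $\La_r$. The operators $T_R$ preserve monotonicity, and $T_{R'}T_R=T_{R'}$ for $R'\geq R$.

The \emph{influence} of $\La_r$ on an increasing function $g$ is
\[
J_r(g)=\phi^{\La_r\to1}(g)-\phi^{\La_r\to0}(g).
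\]
It is nondecreasing in $r$ and does not depend on the weights in $\La_r$. It bounds the oscillation of $\phi(g\mid\omega_{\La_r})$.

\begin{proposition}\label{p.harnack}
For every $\ep>0$ there are $c,r_0>0$ with the following property. Let $r_0\le r\le L_*(p)/16$, and let $\phi$ be $p$-homogeneous on $\La_{16r}$. Let $F\in\cV_r$ be increasing, with $\|F\|\le1$ and $\|T_{2r}F\|\ge\ep$. Then every $g$ exterior to $\La_{8r}$ satisfies
\[
\Cov(F,g)\ge c\,\big(J_{4r}(g)-\ep J_{8r}(g)\big).
\]
\end{proposition}

We begin by showing that influence is detected by crossing events. Let $\cC_1,\dots,\cC_8$ be the long and short crossing events of the four rectangles associated with $(\La_k,\La_{2k})$. For increasing events $A_i$, the functions $\sum\mathbf 1_{A_i}-\mathbf 1_{\cap A_i}$ and $\sum\mathbf 1_{A_i}-\mathbf 1_{\cup A_i}$ are increasing. Hence FKG and (P1) give, for every increasing $f$,
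\begin{equation}\label{e.eight}
\phi(f\mid\cO)-\phi(f\mid\cO^*)=\frac{\Cov(f,\cO)}{\phi(\cO)}+\frac{\Cov(f,(\cO^*)^c)}{\phi(\cO^*)}\lesssim\sum_{i=1}^8\Cov(f,\cC_i).
\end{equation}

Let $Q$ be one of these rectangles, viewed so that the crossing $\cC(Q)$ under consideration is horizontal. Push its left and right sides outwards by $\lfloor\eta k\rfloor$ to get a rectangle $H$. Do the same with the top and bottom sides to get a rectangle $V$. The \emph{cross} $H\cup V$ consists of $Q$ and four \emph{arms}. A \emph{switch} on this cross consists of:
\begin{itemize}
\item a path $\Gamma$ crossing $H$ horizontally and a dual path $\Gamma^*$ crossing $V$ vertically;
\item the set $S$ formed by the edges of $H$ on or below $\Gamma$, and the edges of $V$ crossed by $\Gamma^*$ or to its left;
\item configurations $\zeta\le\zeta'$ on $S$, with $\Gamma$ open in $\zeta'$ and $\Gamma^*$ dual-open in $\zeta$.
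\end{itemize}

\begin{lemma}\label{l.switch}
For $\ep>0$ there is a small $\eta>0$ such that the following holds for large $k\le L_*(p)$. Let $\phi$ be $p$-homogeneous on a macroscopic neighbourhood of $Q$. Let $0\le F\le1$ be increasing, with $\Cov(F,\cC(Q))\ge\ep$. Then for every increasing $g$ there is a switch with
\[
\Cov(F,g)\ge\tfrac\ep4\,\big(\phi(g\mid\zeta')-\phi(g\mid\zeta)\big).
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the probability measure proportional to $(1+F)\phi$. Then $\mu\le2\phi$ and $\mu(\cC(Q))-\phi(\cC(Q))\ge\ep/2$. By Lemma~\ref{l.cont}, we can choose $\eta$ so that $\mu(\cC(H))-\phi(\cC(V))\ge\ep/4$, both crossings being horizontal.

For partial configurations $\zeta\le\zeta'$, FKG shows that $\mu(\cdot\mid\zeta')$ dominates $\phi(\cdot\mid\zeta')$, which dominates $\phi(\cdot\mid\zeta)$. We can thus sample $\omega\le\omega'$ with laws $\phi$ and $\mu$, one edge at a time, in an adaptive order. First reveal the lowest $\omega'$-open crossing of $H$, and then the leftmost $\omega$-dual vertical crossing of $V$. Both exist with probability at least $\ep/4$, and in that case the revealed data form a switch. If $S$ denotes the revealed set, then
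\[
\Cov(F,g)\ge\mu(g)-\phi(g)\ge\E\big[\phi(g\mid\omega'_S)-\phi(g\mid\omega_S)\big].
\]
The integrand is nonnegative. Choose the switch that minimizes it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.harnack}]
By FKG and normalization, we may assume $J_{8r}(g)=1$ and $J_{4r}(g)\ge\ep$. We must show that $\Cov(F,g)\gtrsim1$. In this proof, constants depend on $\ep$.

\emph{A switch for $F$.} By \eqref{e.in} and \eqref{e.eight} with $k=r$, the function $F$ has covariance $\gtrsim1$ with one of the eight crossing events. Lemma~\ref{l.switch} gives a switch inside $\La_{3r}$. Let $\Gamma_L$ and $\Gamma_R$ be the sets of vertices of $\Gamma$ in the left and right arms. Let $\psi$ be $\phi(\cdot\mid\zeta)$ with $\Gamma_L$ wired and, separately, $\Gamma_R$ wired. Then $\psi$ dominates $\phi(\cdot\mid\zeta)$. Since $\Gamma$ is open in $\zeta'$, the measure obtained by also wiring $\Gamma_L$ to $\Gamma_R$ is dominated by $\phi(\cdot\mid\zeta')$. With $x=\mathbf 1_{\Gamma_L\lra\Gamma_R}$, formula \eqref{e.wire} gives
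\[
\Cov(F,g)\gtrsim\Cov_\psi(g,x).
\]

\emph{A switch for $g$.} The function $G=\psi(g\mid\omega_{\La_{8r}})$ is increasing and has oscillation at most $1$. Apply \eqref{e.out} and \eqref{e.eight} to $\psi$ and $g$, with $k=4r$. They show that $G$ has $\psi$-covariance $\gtrsim J_{4r}(g)\geq\ep$ with a crossing event in $\La_{8r}\setminus\La_{4r}$. By \eqref{e.cond} and Lemma~\ref{l.switch}, there is a second switch, outside $\La_{3r}$ and denoted with tildes, such that
\[
\Cov_\psi(g,x)\ge\Cov_\psi(G,x)\gtrsim\psi(x\mid\tilde\zeta')-\psi(x\mid\tilde\zeta).
\]
Let $\tilde\psi$ be $\psi(\cdot\mid\tilde\zeta)$ with $\tilde\Gamma_L$ and $\tilde\Gamma_R$ wired separately. Its law on the edges outside $\tilde S$ lies between the two conditional laws, and $\tilde\zeta'$ connects $\tilde\Gamma_L$ to $\tilde\Gamma_R$. The last difference is therefore at least $\tilde\psi(E)$, where
\[
E=\{\Gamma_L\lra\tilde\Gamma_R,\ \Gamma_R\lra\tilde\Gamma_L,\ \Gamma_L\not\lra\Gamma_R\}.
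\]

\emph{Joining the switches.} Choose four disjoint tubes in $\La_{15r}$, of width $\gtrsim r$, joining the left, top, right and bottom arms of the first cross to the right, top, left and bottom arms of the second. This is possible because the cyclic order is reversed. Each tube reaches a horizontal arm from above and a vertical arm from the right, traverses it, and ends just beyond it. Otherwise the tubes avoid both crosses.

Consider the tube meeting $\Gamma_L$ and $\tilde\Gamma_R$. Let $\mathcal T$ be the part that can be reached from its middle without passing through these sets. It contains no edge of $S\cup\tilde S$. Under the free measure on the tube, the edges outside $\mathcal T$ can only wire vertices of $\Gamma_L$ among themselves and vertices of $\tilde\Gamma_R$ among themselves. These wirings are present in $\tilde\psi$. Thus, given everything outside the tube, the law of $\tilde\psi$ on $\mathcal T$ dominates that of the free measure on the tube. By (P1), the connection $\Gamma_L\lra\tilde\Gamma_R$ occurs in the tube with conditional probability $\gtrsim1$. The same holds for $\Gamma_R\lra\tilde\Gamma_L$. By the dual argument, each of the other two tubes contains a dual path from $\Gamma^*$ to $\tilde\Gamma^*$ with conditional probability $\gtrsim1$.

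These two dual paths, together with $\Gamma^*$ and $\tilde\Gamma^*$, contain a dual circuit separating the left arm of the first cross from its right arm. No wired set has vertices on both sides of this circuit. So $E$ occurs when all four paths exist, and $\tilde\psi(E)\gtrsim1$.
\end{proof}

\subsection{The charge of a local perturbation}

In this subsection $p=p_c$. For $F\in\cV_r$, put $|F|=\|F\|/\Delta(r)$.

\begin{lemma}\label{l.bounded}
For $F\in\cV_r$ and $R\ge r$, we have $|T_RF|\lesssim|F|$.
\end{lemma}

\begin{proof}
By (P2), we may assume $R\ge8r$. Let $F^k$ be the value of $F$ when $\partial\La_k$ is wired. Let $k$ run through $r,2r,4r,\dots$, up to the last value $k_*\le R/2$, and write
\[
F=F^r+\sum_{k<k_*}(F^{2k}-F^k)+(F-F^{k_*}).
\]
The first term is constant. The term of index $k$ depends on the edges of $\La_{2k}$, is bounded by $\|F\|$, and vanishes off $A_4(r,k)$. By (P3) and (P4), it contributes at most $C\|F\|(r/k)^\delta\Delta(R)/\Delta(r)$ to $\|T_RF\|$. The last term vanishes off $A_4(r,k_*)$ and is bounded by (P4). Summing gives the claim.
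\end{proof}

By a diagonal argument, there is a sequence $R\to\infty$ along which the \emph{charge}
\[
\ell(F)=\lim\frac{T_RF(1)-T_RF(0)}{\Delta(R)}
\]
exists for all $r$ and all $F\in\cV_r$. It is linear, invariant under the $T_R$, nonnegative on increasing functions, and bounded by $C|F|$. For a local function $f$, put $\ell(f)=\ell(T_Rf)$. Thus $\ell(\omega_e)=1$, and $\ell(\cC(\La_r))\asymp1/\Delta(r)$ by (P2).

For $s\ge2$, let $f_s$ be the indicator that all edges of $\La_s$ are open, divided by its $\phi_c$-expectation. Let $f_1$ be the number of open edges among the two going right and up from the origin. Put $m_s=\ell(f_s)$, so that $m_1=2$.

The density $\varrho_R$ of $\phi^1_{\La_R}$ with respect to $\phi^0_{\La_R}$ is exterior to every smaller box. For a local event $A$,
\[
\frac{\ell(A)}{\phi_c(A)}=\lim\frac{\phi^0_{\La_R}(\varrho_R\mid A)-1}{\Delta(R)}.
\]
Hence $\ell(A)/\phi_c(A)\le m_s$ whenever $A$ depends on $\La_s$ and $s\geq2$. Taking $A=\cC(\La_s)$, and using (P3) and \eqref{e.out}, we obtain
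\begin{equation}\label{e.ms}
m_s\asymp\frac1{\Delta(s)},\qquad m_s\le\frac{\ell(\cO(\La_s,\La_{s'}))}{\phi_c(\cO(\La_s,\La_{s'}))}\le m_{s'}\quad(2\le s<s'-1).
\end{equation}

\begin{proposition}[Ratio limit theorem]\label{p.ratio}
There is $\alpha\in(0,\delta)$ such that, for increasing $F^\pm\in\cV_r$ with equal charges and all $R\ge r$,
\[
|T_R(F^+-F^-)|\lesssim(r/R)^\alpha\max(|F^+|,|F^-|).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{l.bounded}, we may assume that $r$ is large.

\emph{Step 1: a common part.} We claim that there is $u_r\in\cV_{16r}$, with $\ell(u_r)=1$ and $|u_r|\lesssim1$, that has the following property. Given $K_1$ and $\ep$, there is $\kappa(\ep)>0$ such that, for large $r$ and increasing $F\in\cV_r$,
\begin{equation}\label{e.minor}
|F|\le K_1\ \text{ and }\ |T_{2r}F|\ge\ep\quad\Longrightarrow\quad T_{16r}F-\kappa(\ep)u_r\text{ is increasing}.
\end{equation}
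Let $f_k^*$ be defined like $f_k$, with closed edges. Put $v_k=T_{16r}(f_k-f_k^*)$ for $k\in\{4r,8r\}$. Then $\|v_k\|\lesssim1$ and $\ell(v_k)\asymp1/\Delta(r)$. For a small fixed $\beta>0$, the function $w=v_{4r}-\beta v_{8r}$ thus has $\ell(w)\asymp1/\Delta(r)$. Set $u_r=w/\ell(w)$.

Let $\xi'$ be obtained from a boundary condition $\xi$ on $\La_{16r}$ by merging two classes, and let $\nabla$ denote the increment from $\xi$ to $\xi'$. Work under $\phi^\xi_{\La_{16r}}$, and let $x$ be the indicator that the two classes are connected. By \eqref{e.wire} and the bounded densities in (P1),
\[
\nabla v_k\asymp J_k(x),\qquad \nabla T_{16r}F\ge\tfrac{q-1}q\,\Cov(F,x).
\]
Apply Proposition~\ref{p.harnack} to $F/(K_1\Delta(r))$ and $x$, with a parameter that is small compared to $\ep/K_1$ and to $\beta$. It gives $\nabla T_{16r}F\ge c\,\Delta(r)\nabla w$. Since also $\nabla T_{16r}F\ge0$, this proves \eqref{e.minor}.

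\emph{Step 2: contraction.} Fix $K_0\geq1$ such that $|T_RF|\le K_0|F|$, $|\ell(F)|\le K_0|F|$ and $|u_r|\le K_0$ always hold. Put $K_1=K_0+K_0^3$, $\theta=1/(2K_0)$ and $\ep=\kappa(\theta)/K_0$. Start from $F_0^\pm=F^\pm$, normalized so that $|F_0^\pm|\le1$, and let $r_j=16^jr$. As long as the common charge of $F_j^\pm$ is at least $\kappa(\theta)$, define
\[
F^\pm_{j+1}=T_{r_{j+1}}F_j^\pm-\kappa(\ep)u_{r_j}.
\]
We check by induction that $F^\pm_j$ are increasing and $|F_j^\pm|\le K_1$. If the charge is at least $\kappa(\theta)$, then $|T_{2r_j}F_j^\pm|\ge\ep$, so $F_{j+1}^\pm$ are increasing by \eqref{e.minor}. Their charge is nonnegative, whence $(j+1)\kappa(\ep)\le K_0$. Expanding the recursion then gives $|F_{j+1}^\pm|\le K_0+K_0^2(j+1)\kappa(\ep)\le K_1$.

The procedure stops after at most $K_0/\kappa(\ep)$ steps, with a charge smaller than $\kappa(\theta)$. At that point $|T_{2r_j}F_j^\pm|<\theta$, since otherwise \eqref{e.minor} would force a charge at least $\kappa(\theta)$. The difference $F^+_j-F^-_j$ equals $T_{r_j}(F^+-F^-)$. So, for a constant $K$, the function $T_{Kr}(F^+-F^-)$ is a difference of two increasing functions with equal charges and $|\cdot|\le1/2$. Iterating and using Lemma~\ref{l.bounded} completes the proof.
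\end{proof}

We now measure the effect of a perturbation on a distant event. Put
\[
D_1g=\Cov(f_1,g),\qquad D_sg=\phi^{\La_s\to1}(g)-\phi(g)\quad(s\ge2).
\]
For increasing $g$, we have $0\le D_sg\le J_s(g)$.

\begin{lemma}\label{l.local}
Let $1\le s\le s'$, and let $R\ge32s'$ be a power of $2$. Let $\phi$ be critical on $\La_{2R}$, and let $g$ be exterior to $\La_R$. Then
\begin{equation}\label{e.loc1}
\Big|\frac{D_sg}{m_s}-\frac{D_{s'}g}{m_{s'}}\Big|\lesssim\Big(\frac{s'}s\Big)^2\Big(\frac{s'}R\Big)^\alpha\Delta(R)J_R(g).
\end{equation}
For each small $\ep>0$ and $R\ge R_0(\ep)$, we also have
\begin{equation}\label{e.loc2}
\frac{D_sg}{m_s}\ge c_\ep\,\Delta(R)\big(J_{R/2}(g)-\ep J_R(g)\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\hat f_s=f_s/m_s$. It has charge $1$, and $|T_k\hat f_s|\lesssim1$ for $k\ge2s$ by (P3). For $s\ge2$, we have $D_sg/m_s=\Cov(\hat f_s,g)/\phi(f_s)$, where $\phi(f_s)\asymp1$ and $\phi(f_s)=1+O((s/R)^\delta)$. For $s=1$ the denominator is absent. Inequality \eqref{e.loc2} follows from \eqref{e.cond} and Proposition~\ref{p.harnack}, applied with $r=R/8$ to a multiple of $T_r\hat f_s$.

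For \eqref{e.loc1}, let $G=\phi(g\mid\omega_{\La_R})$. It depends only on the partition of $\partial\La_R$ induced from inside. Let $G^k$ be its value after opening $\La_k$, so that $G^R$ is constant. The difference $G^k-G^{2k}$ depends on the edges outside $\La_k$, is bounded by $J_R(g)$, and vanishes off $A_4(2k,R)$. Similarly, $G-G^k$ vanishes off $A_4(k,R)$. Let $k_0$ be a power of $2$ and let $f$ depend on $\La_{k_0/2}$. Telescoping over dyadic $k$ and using (P4), we get
\[
|\Cov(f,g)|\lesssim\Delta(R)J_R(g)\Big[\frac{\phi_c(|f|)}{\Delta(k_0)}\Big(\frac{k_0}R\Big)^\delta+\sum_{k_0\le k<R}|T_kf|\Big(\frac kR\Big)^\delta\Big].
\]
With $f=\hat f_s$ and $k_0\asymp s$, this gives $|\Cov(\hat f_s,g)|\lesssim\Delta(R)J_R(g)$, and likewise for $s'$. The denominators $\phi(f_s)$ and $\phi(f_{s'})$ may therefore be replaced by $1$. Now take $f=\hat f_s-\hat f_{s'}$ and $k_0\asymp s'$. Then $\phi_c(|f|)\lesssim\Delta(s)\lesssim(s'/s)^2\Delta(k_0)$, and $|T_kf|\lesssim(s'/k)^\alpha$ by Proposition~\ref{p.ratio}. This gives \eqref{e.loc1}.
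\end{proof}

\subsection{Replacing temperature by holes}

To control the effect of perturbations near the boundary of a quad, we average over quads. A \emph{sliding quad} is a family
\[
Q_t=\varphi\big([-b_1+\eta t,b_1-\eta t]\times[-b_2-\eta t,b_2+\eta t]\big),\qquad t\in[0,1],
\]
where $0<\eta<b_1$, $b_2>0$, and $\varphi$ is a smooth embedding of a neighbourhood of these rectangles. Crossings go from left to right, so they become easier as $t$ grows. A \emph{test} is a family $A_t^n$, given by a fixed finite combination of unions and intersections of events $\cC(nQ_t^j)$. Put $\bar A^n=\int_0^1\mathbf 1_{A^n_t}\,dt$.

A path that follows a crossing of $nQ_t$ within distance $\theta n$ contains a crossing of $nQ_{t+C\theta}$. In particular, for every configuration,
\begin{equation}\label{e.slide}
|\bar A^{bn}-\bar A^n|\le C|b-1|.
\end{equation}

Fix a test and $N\ge1$. Write $\tau=\tau(n)$ and $\nu_s=2\tau/m_s$. The \emph{perturbation of size $s$ and strength $\lambda\ge0$} of the critical model is defined as follows.
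\begin{itemize}
\item For $s=1$, set $h_e=\lambda\tau$ on the edges going right and up from the vertices of $\La_{Nn}$.
\item For $s\ge2$, take a Poisson process on the vertices of $\La_{Nn}$, with intensity $\lambda\nu_s$ per vertex. For each of its points $z$, set the weights in the hole $\La_s(z)=z+\La_s$ to $1$.
\end{itemize}
Let $\Phi_s(\lambda)=\E[\phi(\bar A^n)]$. Here $\phi$ is the resulting FK measure and $\E$ averages over the holes.

\begin{proposition}\label{p.holes}
There is $\gamma>0$ with the following property. For every test, $N$ and $\lambda_0$, there are $C,\sigma_0>0$ such that, for $\lambda\le\lambda_0$ and $2\le s\le\sigma_0n$,
\[
\Phi_s((1-\ep)\lambda)-\ep\le\Phi_1(\lambda)\le\Phi_s((1+\ep)\lambda)+\ep,\qquad\text{where }\ep=C(s/n)^\gamma.
\]
\end{proposition}

\begin{proof}
Set $a=1+3/\alpha$ and $\gamma=\delta/(4a+6)$. Given $s\geq1$, let
\[
\vartheta=s/n,\qquad M=\vartheta^{-\gamma},\qquad R_*=sM^{a+1},\qquad s<s'\le sM.
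\]
We assume that $\vartheta$ is small, so $M$ is large. Superpose independent perturbations of sizes $s$ and $s'$, with bounded strengths $\lambda_1$ and $\lambda_2$. Let $\Phi(\lambda_1,\lambda_2)$ be the resulting expectation of $\bar A^n$. We shall prove
\begin{equation}\label{e.pde}
|\partial_1\Phi-\partial_2\Phi|\lesssim M^{-1}(1+\partial_1\Phi).
\end{equation}
Integrating \eqref{e.pde} along the segments from $(\lambda,0)$ to $(0,(1\pm C/M)\lambda)$ gives the inequalities of the proposition for the pair of sizes $(s,s')$, with $\ep=C'/M$. Now start from $s_0=1$ and take $s_{j+1}=\lfloor s_j(n/s_j)^\gamma\rfloor$, shortening the last step to reach the desired size. The errors $(s_j/n)^\gamma$ grow geometrically, so the proposition follows.

To prove \eqref{e.pde}, centre the operators $D$ and $J$ at a vertex $z$, and define
\[
d_z(t)=\nu_s\,\E[D_sA_t^n],\qquad d'_z(t)=\nu_{s'}\,\E[D_{s'}A^n_t],\qquad \cJ_t(k)=\E[J_k(A^n_t)].
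\]
Differentiation in $h_e$, or in the Poisson intensity, gives
\[
\partial_1\Phi=\sum_{z\in\La_{Nn}}\int_0^1d_z(t)\,dt,\qquad \partial_2\Phi=\sum_{z\in\La_{Nn}}\int_0^1d'_z(t)\,dt.
\]
By (P2) and \eqref{e.ms}, for $s\le R\le R_*$,
\begin{equation}\label{e.nu}
\nu_{s'}\lesssim\nu_s\lesssim s^{-2}M^{-4a-6},\qquad \nu_s\lesssim M^{2a+2}\,\tau\Delta(R).
\end{equation}
Let $I_z$ be the set of $t$ for which $\La_{R_*}(z)$ meets the boundary of one of the quads $nQ_t^j$.

\emph{Step 1: away from the boundaries.} Let $t\notin I_z$, and drop $t$ from the notation. We claim that
\begin{equation}\label{e.bulk}
|d_z-d_z'|\lesssim M^{-1}d_z+\vartheta n^{-2},\qquad \nu_s\cJ(s')\lesssim M^{2a+2}d_z+\vartheta n^{-2}.
\end{equation}
Let $R$ be a power of $2$ with $2sM^a\le R\le R_*/4$. Let $\phi'$ be $\phi$ with its weights in $\La_{2R}(z)$ reset to $p_c$. The function $\phi(A^n_t\mid\omega_{\La_{4R}(z)})$ is the same for $\phi$ and $\phi'$, and has oscillation $J_{4R}$.

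Some hole meets $\La_{2R}(z)$ with probability $O(\nu_sR^2)$. This event is independent of $J_{4R}$, since it concerns only holes contained in $\La_{4R}(z)$. When it fails, $\phi=\phi'$ if $s\ge2$, and the two measures have density ratio $1+O(\nu_1R^2)$ if $s=1$. Hence replacing $\phi$ by $\phi'$ changes the expectations of $D_s$, $D_{s'}$ and $J_{R/2}$ by $O(\nu_sR^2\cJ(4R))$.

Apply Lemma~\ref{l.local} to $\phi'$. We have $(s'/s)^2(s'/R)^\alpha\le M^{-1}$, and \eqref{e.nu} gives $\nu_s^2R^2\lesssim M^{-1}\tau\Delta(R)$ and $\nu_sR^2\lesssim M^{-1}$. Therefore
\begin{align}
|d_z-d'_z|&\lesssim M^{-1}\tau\Delta(R)\,\cJ(4R),\label{e.err}\\
d_z&\ge\tau\Delta(R)\Big[c_\ep\big(\cJ(R/2)-\ep\cJ(4R)\big)-CM^{-1}\cJ(4R)\Big].\label{e.main}
\end{align}
Let $W=8^{3/\gamma}$. There are at least $\log_8M-3$ admissible radii $R_0,8R_0,8^2R_0,\dots$. Suppose one of them satisfies $\cJ(4R)\le W\cJ(R/2)$. Then \eqref{e.main}, with $\ep\le1/(2W)$, gives $d_z\gtrsim\tau\Delta(R)\cJ(4R)$. In this case \eqref{e.bulk} follows from \eqref{e.err} and \eqref{e.nu}. Otherwise, since $\cJ\le1$,
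\[
\cJ(s')\le\cJ(R_0/2)\lesssim W^{-\log_8M}=\vartheta^3.
\]
Then $d_z$, $d'_z$ and $\nu_s\cJ(s')$ are all $O(\nu_s\vartheta^3)=O(\vartheta n^{-2})$, and \eqref{e.bulk} holds again.

\emph{Step 2: near the boundaries.} Extend the test by letting $A^n_t$ be empty for $t<0$ and certain for $t>1$. For these $t$, the influences vanish and \eqref{e.bulk} is trivial. The function $\Pi(t)=\E[\phi(A_t^n)]$ is nondecreasing. Put $v=\vartheta M^{3a+4}$. For $0\le y\le v$, we have
\[
J_{s'}(A_t^n)\le\phi^{\La_{s'}(z)\to1}(A^n_{t+y})-\phi^{\La_{s'}(z)\to0}(A^n_{t-y}),
\]
and therefore
\[
\cJ_t(s')\le\cJ_{t+y}(s')+\cJ_{t-y}(s')+\Pi(t+v)-\Pi(t-v).
\]
The set $I_z$ has measure $\lesssim R_*/n=vM^{-2a-3}$. So at least half of the $y\in[0,v]$ satisfy $t\pm y\notin I_z$. Average over these $y$, apply the second bound of \eqref{e.bulk}, and integrate over $t\in I_z$. Since $d_z+d_z'\lesssim\nu_s\cJ(s')$, this gives
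\[
\int_{I_z}(d_z+d_z')\,dt\lesssim M^{-1}\int_0^1d_z\,dt+\vartheta n^{-2}+\nu_s\int_{I_z}\big(\Pi(t+v)-\Pi(t-v)\big)\,dt.
\]
Each $t$ belongs to $I_z$ for $O(nR_*)$ vertices $z$, and $\int(\Pi(t+v)-\Pi(t-v))\,dt\le2v$. The last terms thus sum over $z$ to $O(\nu_snR_*v)$, which is $O(M^{-1})$ by \eqref{e.nu}. Adding the first bound of \eqref{e.bulk}, summed over $z$ and integrated over $t\notin I_z$, gives \eqref{e.pde}.
\end{proof}

\subsection{Consequences of the critical scaling limit}\label{s.crit}

We now use the following result.
\begin{enumerate}
\item[(P6)] Under $\phi_c$, the collection of unoriented interface loops of $\frac1n\omega$ converges in law. That is, in a suitable coupling, the macroscopic loops in any bounded region are matched one-to-one with those of a locally finite limit, and converge uniformly up to reparametrization.
\end{enumerate}
For $1\le q\le4$ this is proved in \cite{OAIcrit}. For $q=2$ \cite{KS} and $q=4$ \cite{ADHLM}, convergence is also known in bounded domains, and it passes to the plane by (P3).

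\begin{lemma}\label{l.crit}
Let $\bar A^n$ come from a test, and let $B^n$ be a fixed Boolean combination of crossing events of rectangles dilated by $n$. Then $\phi_c(\bar A^n\mathbf 1_{B^n})$ and $\phi_c(B^n)$ converge.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.cont}, the rectangles can be replaced by sliding quads. The loops colour the plane primal ($+1$) and dual ($-1$). Crossing by an open path and crossing by the primal colour differ only by a shift of $t$ of order $1/n$. It thus suffices to show that, for almost every $t$, the joint law of the colour crossings of finitely many $Q_t^j$ converges.

Let the quads lie in a ball $B_0$, and take a concentric ball $B_1$ of large generic radius. By (P1), with probability close to $1$, no loop meeting $B_0$ leaves $B_1$. We work on this event. Let $\chi$ be the colour just inside the innermost loop that surrounds $B_0$ and is not contained in $B_1$.

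Fix a quad $Q=Q^j_t$ and an interior point $y$. The loops that meet $\partial Q$ cut $Q$ along disjoint chords. If a chord joins two opposite sides, it decides the crossing event. Otherwise each chord cuts off a piece containing at most one corner. The remaining region touches all four sides, and $Q$ is crossed exactly when that region is primal. Its colour is $\chi(-1)^{N_1+N_2}$. Here $N_1$ counts the loops around $y$ that are contained in $B_1$ but not in $Q$, and $N_2$ counts the chords that cut off $y$.

By (P1), almost surely no limit loop passes through $y$ or a corner of $Q$. In the coordinates given by $\varphi^{-1}$, the limit loops have only countably many local extreme values. So, for almost every $t$, almost surely they cross the sides of $Q$ whenever they touch them. The macroscopic chords then converge, and so do $N_1$ and $N_2$.

Finally, duality moves the loops by $O(1/n)$ and reverses $\chi$. Hence $\chi$ is asymptotically a fair sign, independent of the loops; a similar use of duality appears in \cite{Pei}. Letting $B_1$ grow completes the proof.
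\end{proof}

\begin{lemma}\label{l.regular}
The function $\Delta$ is regularly varying with an index $-\iota\in(-2,0)$, and $m_s\Delta(s)$ has a limit in $(0,\infty)$.
\end{lemma}

\begin{proof}
Put $\ell_n=\ell(\cC(\La_n))\asymp1/\Delta(n)$. Fix $b\in(1,2]$ and let
\[
E_R(f)=\phi_c(f\mid\cO(\La_R,\La_{bR}))-\phi_c(f\mid\cO^*(\La_R,\La_{bR})).
\]
By \eqref{e.in}, $\Delta(bR)\le E_R(\omega_e)\le\Delta(R)$. Let $B^n$ be an intersection of crossing events of dilated rectangles. Proposition~\ref{p.ratio}, applied to $B^n$ and $\ell(B^n)\omega_e$, gives for large $K$
\begin{equation}\label{e.EK}
E_{Kn}(B^n)=E_{Kn}(\omega_e)\big[\ell(B^n)+O(K^{-\alpha}\ell_n)\big].
\end{equation}
The left side converges as $n\to\infty$, by Lemma~\ref{l.crit}. For $B^n=\cC(\La_n)$, its limit is positive by (P2). Dividing \eqref{e.EK} by this special case, and letting $n\to\infty$ and then $K\to\infty$, shows that $\ell(B^n)/\ell_n$ converges.

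In particular, $\ell_{b'n}/\ell_n$ converges for every $b'>0$. So $\ell_n$ is regularly varying, with an index $\iota$ that lies in $(0,2)$ by (P2). Taking $B^n=\cC(\La_n)$ in \eqref{e.EK} now shows that $\ell_RE_R(\omega_e)$ converges. The bounds on $E_R(\omega_e)$ then give
\[
\limsup\ell_R\Delta(R)\le b^\iota\liminf\ell_R\Delta(R).
\]
Letting $b\to1$, we see that $\ell_R\Delta(R)$ converges. In the same way, \eqref{e.ms} with $s'=bs$ gives $\limsup m_s/\ell_s\le b^\iota\liminf m_s/\ell_s$, so $m_s/\ell_s$ converges. Both limits are positive and finite.
\end{proof}

\subsection{Proof of Theorem~\ref{t.limit}}

Fix a test and put $\Theta_n(\lambda)=\phi_{\lambda\tau(n)}(\bar A^n)$. We first show that $\Theta_n$ converges to a continuous function. Duality preserves the class of tests, up to complementation and shifts of $t$ of order $1/n$. So we may take $\lambda\ge0$.

\paragraph{Macroscopic holes.}
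Fix $N$ and small $\sigma\gg\eta>0$. Take holes of size $\sigma n$, and let $B$ be their union. Let $B^+$ be the union of the same holes enlarged to size $\sigma'n$, where $\sigma'=\sigma+20\eta$. Let $\mathcal N$ be the intersection of the events $\cO(\La_{\eta n}(y),\La_{2\eta n}(y))$, over the $y\in\eta n\Z^2$ within distance $10\eta n$ of $B$. We claim that
\begin{equation}\label{e.net}
\phi_c^{B\to1}(\bar A^n)-C\eta\le\phi_c(\bar A^n\mid\mathcal N)\le\phi_c^{B^+\to1}(\bar A^n).
\end{equation}
The second inequality holds because $\mathcal N$ depends only on $B^+$.

For the first, note that on $\mathcal N$ each hole is surrounded by an open circuit within distance $5\eta n$. Reveal the innermost such circuits and their interiors. Let $\hat\omega$ be $\omega$ with the revealed set opened. The revealed edges induce the same boundary condition in $\omega$ and in $\hat\omega$. Since $\mathcal N$ is increasing, FKG shows that the law of $\hat\omega$ given $\mathcal N$ dominates $\phi_c^{B\to1}$. On $\mathcal N$, the circuits around neighbouring points $y$ meet and form an open net. Using this net, any $\hat\omega$-open crossing can be followed within distance $C\eta n$ by an $\omega$-open path. Thus $\bar A^n(\hat\omega)\le\bar A^n(\omega)+C\eta$, which proves \eqref{e.net}.

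By Lemma~\ref{l.regular}, $n^2\nu_{\sigma n}$ converges. The rescaled centres of the holes therefore converge to a Poisson process. By Lemma~\ref{l.crit}, the average over the holes of $\phi_c(\bar A^n\mid\mathcal N)$ converges. Moreover, $\nu_{\sigma n}/\nu_{\sigma'n}\to(\sigma'/\sigma)^\iota$. So \eqref{e.net} gives
\[
\limsup_n\Phi_{\sigma n}(\lambda)\le\liminf_n\Phi_{\sigma'n}(\lambda')+C\eta\qquad\text{for }\lambda'>(\sigma'/\sigma)^\iota\lambda.
\]
Apply Proposition~\ref{p.holes} to both sides, and let $\eta\to0$ and then $\sigma\to0$. We obtain $\limsup\Phi_1(\lambda)\le\liminf\Phi_1(\lambda')$ whenever $\lambda<\lambda'$.

\paragraph{Convergence of tests.}
For $h\ge0$, the free measure on $\La_{Nn}$ has an open circuit around the quads with probability $1-CN^{-c}$, by (P1) at $p_c$ and monotonicity. Inside such a circuit the boundary condition is irrelevant. Hence $|\Theta_n(\lambda)-\Phi_1(\lambda)|\le CN^{-c}$, and letting $N\to\infty$ gives
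\[
\limsup_n\Theta_n(\lambda)\le\liminf_n\Theta_n(\lambda')\qquad(0\le\lambda<\lambda').
\]
If $b>1$ and $\lambda'<b^{2-\iota}\lambda$, then $\lambda'\tau(bn)\le\lambda\tau(n)$ for large $n$. By \eqref{e.slide}, it follows that $\Theta_{bn}(\lambda')\le\Theta_n(\lambda)+C(b-1)$. Together, these two bounds show that $\Theta_n$ converges to a continuous function on $(0,\infty)$.

At $\lambda=0$, convergence is Lemma~\ref{l.crit}. The expected number of holes of size $\sigma n$ is at most $C_{N,\sigma}\lambda$, so Proposition~\ref{p.holes} gives
\[
0\le\Theta_n(\lambda)-\Theta_n(0)\le CN^{-c}+C_N\sigma^\gamma+C_{N,\sigma}\lambda.
\]
The limit is thus continuous at $0$ as well. By monotonicity, every sequence with $h_n/\tau(n)\to\lambda$ gives the same limit.

\paragraph{Identification of the limit.}
We recall three facts from \cite[Section 1]{SS}. The quad-crossing space is compact and metrizable. The event that $Q_t$ is crossed is closed, lies in the interior of the event that $Q_{t'}$ is crossed for $t'>t$, and is the intersection of the latter events. Crossing events of a dense family of quads generate the Borel $\sigma$-field.

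It follows that any subsequential limit $\mu$ satisfies $\mu(\bar A)=\lim\Theta_n(\lambda)$ for every test. Letting the sliding parameter $\eta$ tend to $0$ determines the $\mu$-probability that any finite family of smooth quads is crossed. So $\mu=\mu_\lambda$ is unique. Its behaviour under dilations follows from $\tau(n)/\tau(n/b)\to b^{\iota-2}$.

By (P5), $n\lesssim L_*(p)$ when $\lambda$ is bounded. Lemma~\ref{l.cont} then shows that the joint law of the crossings of finitely many rectangles converges, to a limit that is continuous in $\lambda$. By (P5) again, the limiting crossing probability of a rectangle tends to $0$ and $1$ as $\lambda\to-\infty$ and $+\infty$.

\paragraph{Strict monotonicity.}
Let $|h|\le\lambda_0\tau(n)$, and let $g$ be the crossing indicator of a rectangle dilated by $n$. Take $r=cn$ with $c=c(\lambda_0)$ small, and centre all boxes at an edge $e$ in the central part of the rectangle. At parameter $p$, (P5) gives $\|T_r\omega_e\|\asymp\|T_{2r}\omega_e\|\asymp\Delta(n)$.

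By (P1), with probability $\gtrsim1$, two open and two dual paths join $\La_{4r}$ to the four sides, so that this box decides the crossing. Thus $J_{4r}(g)\gtrsim1$, while $J_{8r}(g)\le1$. Proposition~\ref{p.harnack} with small $\ep$, together with \eqref{e.cond}, gives $\Cov(\omega_e,g)\gtrsim\Delta(n)$. The other edges have nonnegative covariance with $g$. Summing over $e$, we obtain
\begin{equation}\label{e.strict}
\phi_{\lambda'\tau(n)}(g)-\phi_{\lambda\tau(n)}(g)\ge c(\lambda_0)(\lambda'-\lambda)\qquad(-\lambda_0\le\lambda<\lambda'\le\lambda_0).
\end{equation}
This completes the proof. For $q=2$, the same argument proves \eqref{e.strict} for the free and wired measures on the rectangle.\qed

\subsection{Proofs of Theorems~\ref{t.ising} and \ref{t.kesten}}

Let $P_n(\lambda)$ be the crossing probability $\pi_n^\xi$ at $h=\lambda\tau(n)$. Let $\overline P$ and $\underline P$ be its upper and lower limits as $n\to\infty$. Besides \eqref{e.strict}, we need three properties:
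\begin{enumerate}
\item[(a)] $\overline P(\lambda)\le\underline P(\lambda')$ for $\lambda<\lambda'$;
\item[(b)] $\underline P(0^-)=\overline P(0^+)=\lim_nP_n(0)$;
\item[(c)] $\underline P(-\infty)=0$ and $\overline P(+\infty)=1$.
\end{enumerate}
For $\xi=\infty$, they are contained in Theorem~\ref{t.limit}.

Let $q=2$. The scaling limit of the Ising energy density \cite{HS,CHI} shows that the nearest-neighbour correlations at the centre of $\La_n$, under plus and free boundary conditions, differ by $(c+o(1))/n$ with $c>0$. Since $\phi(\omega_{xy})=\frac p2(1+\langle\sigma_x\sigma_y\rangle)$, we get
\begin{equation}\label{e.energy}
\Delta(n)\sim c'/n,\qquad\tau(n)\sim1/(c'n).
\end{equation}
For $\xi\in\{0,1\}$, property (c) follows from the bound $L^\xi_{\rho,\ep}(p)\lesssim|p-p_c|^{-1}$, valid for all small $\ep$ \cite[Corollary 1.4]{Park}.

To prove (a) and (b) for $\xi=1$, let $b<1$ and let $\mathsf R'$ be a copy of $\mathsf R_{bn}$ centred in $\mathsf R_n$. By \eqref{e.in}, at $h=\lambda\tau(n)$,
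\[
\phi^1_{\mathsf R_n}(\cC(\mathsf R'))\le\phi_h\big(\cC(\mathsf R')\mid\cO(\mathsf R',\mathsf R_n)\big)\le\phi^1_{\mathsf R'}(\cC(\mathsf R')).
\]
By the previous subsection, the middle term converges to a continuous function $M_b(\lambda)$. By Lemma~\ref{l.cont}, the left term is within $C(1-b)^c$ of $P_n(\lambda)$. The right term equals $P_{bn}((b+o(1))\lambda)$. Therefore
\[
\overline P(\lambda)-C(1-b)^c\le M_b(\lambda)\le\underline P(\lambda')\qquad\text{for }\lambda'>b\lambda,
\]
and also for $\lambda=\lambda'=0$. Letting $b\to1$ gives (a). Letting $\lambda\to0$ and then $b\to1$ gives (b). For $\xi=0$, use $\cO^*$ and reverse the inequalities.

We now conclude for $p<p_c$; the other side is symmetric. Since $\ep<\ep_0$, properties (b) and (c) give
\[
\lambda_*:=\sup\{\lambda:\underline P(\lambda)\le\ep\}\in(-\infty,0).
\]
We have $\underline P(\lambda)>\ep$ for $\lambda>\lambda_*$. By (a) and \eqref{e.strict}, we have $\overline P(\lambda)<\ep$ for $\lambda<\lambda_*$. The length $L=L^\xi_{\rho,\ep}(p)$ is therefore finite. It tends to infinity as $p\to p_c$, because $\ep<\ep_0$. By its definition,
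\[
P_L\big(h/\tau(L)\big)\le\ep<P_{L-1}\big(h/\tau(L-1)\big).
\]
Since $\tau(L-1)\sim\tau(L)$, this forces $h/\tau(L)\to\lambda_*$. With Lemma~\ref{l.regular}, this is Theorem~\ref{t.kesten}. With \eqref{e.energy}, it is Theorem~\ref{t.ising}.\qed

\section{What about a pure power law?}

For $q\ne2$, we have not removed the slowly varying factor from the asymptotics of the correlation length. By Theorem~\ref{t.kesten}, the relation $L^\infty_{\rho,\ep}(p)\sim C|p-p_c|^{-1/(2-\iota)}$ is equivalent to a positive answer to the following question, which concerns the critical model alone.

\begin{question}
Does $n^\iota\Delta(n)$ have a limit in $(0,\infty)$?
\end{question}

Two other points are not addressed here. We treated free and wired rectangles only for $q=2$, where near-critical RSW estimates are available up to the boundary. We also obtained covariance of the limit only under dilations.

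\begin{question}
Do the free and wired versions of Theorem~\ref{t.kesten} hold for all $1<q<4$? If $\lambda$ is allowed to vary in space, does a conformal map $f$ act on the limit by $\lambda\mapsto(|f'|^{\iota-2}\lambda)\circ f^{-1}$?
\end{question}

\end{document}
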